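\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\UMD}{\mathrm{UMD}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Stable matrices, unconditional martingale differences, and type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a bounded matrix $M:I\times J\to\R$, we ask how good a Banach
space $X$ can be if $M(i,j)=x_j^*(x_i)$ for bounded families
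$(x_i)\subseteq X$ and $(x_j^*)\subseteq X^*$. If $X$ is superreflexive
then $M$ is stable, that is, it has no arbitrarily large triangular
patterns. We prove that every stable matrix of signs has such a
representation in a $\UMD$ space of type $2$. This characterizes the
sign matrices that factor through a $\UMD$ space. It yields a $\UMD$
space that is not a subspace of a quotient of $[Z,Y]_\theta$ for any
$Y$ and any $Z$ of type $p$ and cotype $q$ with $1/p-1/q<1/4$. For real
matrices the situation is the opposite: we exhibit a stable matrix with
entries in $[0,1]$ whose uniform distance from every matrix that factors
through a space of nontrivial type is at least $1/2$.
\end{abstract}

\section{Introduction}

Let $I,J$ be sets and let $M:I\times J\to\R$ be bounded. We say that $M$
\emph{factors through} a real Banach space $X$ if there are bounded
families $(x_i)_{i\in I}\subseteq X$ and $(x_j^*)_{j\in J}\subseteq X^*$
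such that
\begin{equation}\label{eq:factor}
\forall\,(i,j)\in I\times J,\qquad M(i,j)=x_j^*(x_i).
\end{equation}
The following classical result combines Grothendieck's double limit
criterion~\cite{Gro} with the factorization theorem of Davis, Figiel,
Johnson and Pe{\l}czy\'nski~\cite{DFJP}.

\begin{theorem}[Double limit theorem]\label{thm:classical}
$M$ factors through a reflexive space if and only if
$\lim_k\lim_lM(i_k,j_l)=\lim_l\lim_kM(i_k,j_l)$ for all sequences
$(i_k)\subseteq I$ and $(j_l)\subseteq J$ for which both sides exist.
\end{theorem}

We seek an analogue for the classes of spaces that occur in vector-valued
harmonic analysis. Recall that $X$ is a $\UMD$ space if there is
$\beta<\infty$ such that every $X$-valued martingale $(y_k)_{k=0}^n$ and
all signs $\alpha_0,\ldots,\alpha_n$ satisfy
\begin{equation}\label{eq:umd}
\E\Big\|\sum_{k=0}^n\alpha_k\,dy_k\Big\|^2\le\beta^2\,\E\|y_n\|^2,
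\end{equation}
where $dy_k=y_k-y_{k-1}$ and $y_{-1}=0$. It is enough to test dyadic
martingales, i.e., those adapted to the coordinate filtration of
$\{-1,1\}^n$; see~\cite{HNVW}.

Hyt\"onen and Naor~\cite{HN} obtained a dimension-free Pisier inequality
by two methods. One uses martingale transforms and covers $\UMD$ spaces.
The other transfers a Hilbertian estimate to the complex interpolation
spaces $[H,Y]_\theta$, where $H$ is a Hilbert space and $Y$ is arbitrary.
Their aim was to reach all spaces of nontrivial type. For Pisier's
inequality this was achieved by Ivanisvili, van Handel and
Volberg~\cite{IVV}, who thereby solved Enflo's problem (see
also~\cite{IV,Are}). The comparison of the three classes is a broader
question. A representation~\eqref{eq:factor} gives a lower bound on the
norm of the $X$-valued extension of every operator that correlates with
$M$, so the matrices that factor through a class of spaces limit which
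scalar estimates can extend to that class. Here we determine them for
$\UMD$ spaces, when the entries are signs.

\begin{definition}[Stable matrix]\label{def:stable}
An \emph{$\e$-ladder of length $n$} in $M$ consists of
$i_1,\ldots,i_n\in I$, $j_1,\ldots,j_n\in J$ and $\alpha\in\R$ such that
$$
M(i_k,j_l)\le\alpha\ \text{ if }k<l,\qquad
M(i_k,j_l)\ge\alpha+\e\ \text{ if }k>l.
$$
We call $M$ \emph{stable} if for every $\e>0$ the lengths of its
$\e$-ladders are bounded.
\end{definition}

Applying Theorem~\ref{thm:classical} in an ultrapower shows that a matrix
that factors through a superreflexive space is stable. Stable sign
matrices are plentiful. They include the incidence matrices of bipartite
graphs that omit a fixed complete bipartite subgraph, and the relations
definable in an algebraically closed field. They are also the classes
that can be learned online with a bounded number of
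mistakes~\cite{Lit,ALMM}.

\begin{theorem}\label{thm:main}
The following are equivalent for $M:I\times J\to\{-1,1\}$.
\begin{enumerate}
\item[(a)] $M$ is stable.
\item[(b)] $M$ factors through a $\UMD$ space of type $2$.
\item[(c)] There are a superreflexive space $X$ and bounded families
$(x_i)\subseteq X$, $(x_j^*)\subseteq X^*$ with
$M(i,j)\,x_j^*(x_i)\ge1$ for all $i,j$.
\end{enumerate}
In {\rm(b)}, the norms of the vectors and functionals, the $\UMD$
constant and the type $2$ constant can be bounded in terms of the
maximal length of a $2$-ladder in $M$.
\end{theorem}

Since $\UMD$ spaces are superreflexive, (b) implies (c). Under (c), a
ladder in $M$ is a $2$-ladder in the matrix $(x_j^*(x_i))$, so (c)
implies (a). The content of the theorem is the implication
(a)$\Rightarrow$(b). The space in (b) has an equivalent norm with
modulus of smoothness of power type $2$~\cite{Pis75}, and hence it has
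Markov type $2$~\cite{NPSS} and Enflo type $2$.

The closest earlier results known to us concern operators rather than
spaces. Pisier~\cite{Pis84} characterized Vapnik--Chervonenkis classes by
a type $2$ inequality for the associated operator. Such inequalities do
not in general come from a factorization, and Beauzamy~\cite{Bea} showed
that a uniformly convexifying operator need not factor through a
superreflexive space. For Hilbert spaces, condition (c) is bounded margin
complexity, which is far more restrictive than
stability~\cite{BES,LMSS}.

It is observed in~\cite{HN} that, by an example of Bourgain~\cite{Bou83},
a space of the form $[H,Y]_\theta$ need not be $\UMD$.
Theorem~\ref{thm:main}, applied to finite affine planes, shows that the
reverse inclusion fails as well, even if one allows endpoints that are
not Hilbertian.

\begin{corollary}\label{cor:interpolation}
There is a $\UMD$ space of type $2$ that is not isomorphic to a subspace
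of a quotient of $[Z,Y]_\theta$ whenever $\theta\in(0,1)$, $Y$ is a
Banach space, and $Z$ has type $p$ and cotype $q$ with $1/p-1/q<1/4$.
\end{corollary}

In particular, the extrapolation theorems for Banach lattices of
Pisier~\cite{Pis79} and Rubio de Francia~\cite{RdF} do not extend to
general $\UMD$ spaces.

Stability is preserved under uniform limits. In view of Beauzamy's
example, the natural extension of Theorem~\ref{thm:main} would say that
every stable real matrix is a uniform limit of matrices that factor
through superreflexive spaces. This is false, even for the larger class
of spaces of nontrivial type. Let $\mathcal O$ be the ring of finite sums
of monomials $t^r$, $r\in\mathbb Q\cap[0,\infty)$, with coefficients in
$\F_2$. Put $|0|=0$, and $|z|=2^{-r}$ if $r$ is the least exponent
occurring in $z\ne0$.

\begin{theorem}\label{thm:real}
The matrix $M:\mathcal O^2\times\mathcal O^2\to[0,1]$ given by
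$$
M\big((x,y),(a,b)\big)\eqdef|y+ax+b|
$$
is stable. If $M'$ factors through a Banach space of nontrivial type,
then $\|M-M'\|_\infty\ge1/2$.
\end{theorem}

Thus no such $M'$ approximates $M$ better than a constant does. The
analytic part of Theorem~\ref{thm:real} is an argument of
Lafforgue~\cite{Laf}, and its first assertion is an instance of Ben
Yaacov's theorem on the stability of metric valued fields~\cite{BY}. Our
contribution there is to combine the two; we include short direct proofs.

The proof of Theorem~\ref{thm:main} has three steps. In
Section~\ref{sec:strata} we add auxiliary points to the set of columns of
$M$ and arrange all points in finitely many levels. The auxiliary points
are the predictions of Littlestone's algorithm~\cite{Lit}, and the
condition we impose on them is a variant of the irreducibility
of~\cite{GGKM}. In Section~\ref{sec:space} we define a space of functions
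on these points. It can be viewed as an iterated twisted sum of $\ell_q$
spaces, in the spirit of~\cite{ELP,KP}. Neither type $2$ nor the $\UMD$
property passes to twisted sums in general~\cite{ELP,Kal}, so both have
to be proved directly. We do this in Section~\ref{sec:proof}, by comparing
the value of a martingale at each point with its value at a predictably
chosen point of lower level.

\begin{remark}
We do not characterize the sign matrices that factor through a space of
nontrivial type. They form a strictly larger class, since there are
nonreflexive spaces of type $2$~\cite{Jam,PX}. Nor do we know whether
every real matrix that factors through a superreflexive space is a
uniform limit of matrices that factor through $\UMD$ spaces. No attempt
is made to optimize the constants in Theorem~\ref{thm:main}.
\end{remark}

\section{Stratification}\label{sec:strata}

The \emph{rank}, or Littlestone dimension, of $V\subseteq\{-1,1\}^I$ is
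defined recursively. We set $r(\emptyset)=-1$, and $r(V)\ge0$ if
$V\ne\emptyset$. For $k\ge0$ we declare that $r(V)\ge k+1$ if there is
$i\in I$ for which both sets $\{v\in V:v(i)=\pm1\}$ have rank at least
$k$. Rank is monotone under inclusion. If $0\le r(V)<\infty$, then for
each $i$ at most one of these two sets has rank $r(V)$.

Let $T\subseteq\{-1,1\}^I$ be the set of columns of a stable sign matrix
$M$. By a theorem of Shelah (see~\cite{Hod,ALMM}), $r(T)\le d$ for an
integer $d\ge0$ that depends only on the maximal length of a ladder.
Factorizations, and bounds on the $\UMD$ and type $2$ constants, pass to
ultraproducts. It therefore suffices to prove (a)$\Rightarrow$(b) for
finite submatrices, with constants that depend only on $d$. Until the end
of Section~\ref{sec:proof} we assume that $I$ is finite, and the notation
$\lesssim$, $\asymp$, $O(1)$ hides constants that depend only on $d$.

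A \emph{pattern} is a function $\sigma$ from a subset of $I$ to
$\{-1,1\}$. We write $|\sigma|$ for the size of its domain and
$r(\sigma)$ for the rank of the set of those $t\in T$ that extend
$\sigma$. For $0\le j\le d$, call $\sigma$ \emph{$j$-low} if
$|\sigma|\le j+1$ and $r(\sigma)<d-j$. Let $P_j$ be the set of those
$s\in\{-1,1\}^I$ that extend no $j$-low pattern and for which there is
$c(s)\subseteq I$ with
$$
|c(s)|\le j,\qquad r\big(s|_{c(s)}\big)=d-j.
$$
Let $P_{d+1}=T$, and let $P$ be the \emph{disjoint} union of
$P_0,\ldots,P_{d+1}$. We fix a choice of $c(s)$ for each $s\in P$, taking
$c(s)=\emptyset$ for $s\in P_{d+1}$. Write $\lev s=j$ if $s\in P_j$. The
symbols $P_{<j}$, $P_{\ge j}$, etc., have the obvious meaning. Put
$$
V_s\eqdef\{p\in P_{\ge j}:\ p=s\text{ on }c(s)\}\qquad
(s\in P_j,\ j\le d),
$$
and $V_s=\{s\}$ for $s\in P_{d+1}$.

\begin{lemma}\label{lem:cover}
Let $0\le j\le d+1$.
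\begin{enumerate}
\item[(i)] If $s\in P_j$ then $V_s\cap P_j=\{s\}$.
\item[(ii)] If $|\sigma|\le j$ and $r(\sigma)\le d-j$, then the elements
of $P_{\ge j}$ that extend $\sigma$ can be covered by $O(1)$ sets $V_s$
with $s\in P_{\ge j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both assertions are trivial for $j=d+1$, so let $j\le d$. If
$p\in V_s\cap P_j$ and $p(i)\ne s(i)$, then both extensions of
$s|_{c(s)}$ to $c(s)\cup\{i\}$ have rank at least $d-j$. This
contradicts $r(s|_{c(s)})=d-j$ and proves (i).

We prove (ii) by downward induction on $j$. No element of $P_j$ extends a
$j$-low pattern. By the inductive hypothesis, the elements of $P_{\ge j}$
that extend a given $j$-low pattern can therefore be covered as required.
So we may assume that $r(\sigma)=d-j$. Choose $s\in\{-1,1\}^I$ extending
$\sigma$ in such a way that, for every $i$ outside the domain of
$\sigma$, the pattern $\sigma^i$ obtained from $\sigma$ by assigning the
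value $-s(i)$ to $i$ is $j$-low. Let $p\in P_{\ge j}$ extend $\sigma$.

If $s\in P_j$, then either $p\in V_s$ or $p$ extends $\sigma^i$ for some
$i\in c(s)$. If $s\notin P_j$, then $s|_F$ is $j$-low for some $F$, and
$p$ extends either $s|_F$ or $\sigma^i$ for some $i\in F$. In both cases
at most $j+2$ low patterns are involved.
\end{proof}

Applying Lemma~\ref{lem:cover}(ii) to the empty pattern, we find
$\Gamma_0\subseteq P$ with $|\Gamma_0|\lesssim1$ and
$P=\bigcup_{s\in\Gamma_0}V_s$. Moreover, for $s\in P_j$ and $i\in I$ we
can fix $\Gamma(s,i)\subseteq P_{>j}$ with $|\Gamma(s,i)|\lesssim1$ and
\begin{equation}\label{eq:exceptions}
\{p\in V_s:\ p(i)\ne s(i)\}\subseteq\bigcup_{s'\in\Gamma(s,i)}V_{s'}.
\end{equation}
Indeed, the left hand side is empty if $j=d+1$ or $i\in c(s)$. Otherwise
$s|_{c(s)\cup\{i\}}$ has rank $d-j$, so the other extension of
$s|_{c(s)}$ to $c(s)\cup\{i\}$ is $j$-low. We then use
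Lemma~\ref{lem:cover}(ii) with $j+1$ in place of $j$.

Call $S\subseteq P$ \emph{closed} if $\Gamma(s,i)\subseteq S$ whenever
$s,s'\in S$, $\lev s'\le\lev s$ and $i\in c(s')$. The smallest closed set
$\overline S$ containing a set $S$ is obtained level by level. The points
added at level $j$ are determined by $\overline S\cap P_{<j}$, and there
are $O(|\overline S\cap P_{<j}|^2)$ of them. Hence
$\overline S\cap P_{<j}$ depends only on $S\cap P_{<j}$, and with
$\kappa\eqdef2^{d+1}$ we have
\begin{equation}\label{eq:growth}
|\overline S|\lesssim|S|^\kappa,\qquad
\overline S\cap P_j\subseteq S\cup\overline{S\cap P_{<j}}.
\end{equation}
Finally, we introduce a base point $o\notin P$ of level $-1$, which lies
in none of the sets $V_s$.

\begin{lemma}\label{lem:retraction}
Let $S$ be closed. If $p\in\bigcup_{s\in S}V_s$, there is a unique
$s\in S$ of maximal level with $p\in V_s$. Denote it by $\pi_Sp$, and put
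$\pi_Sp=o$ for all other $p\in P\cup\{o\}$. If $S\subseteq S'$ are
closed, then the following hold.
\begin{enumerate}
\item[(R1)] $\pi_Sp=p$ for $p\in S$, and $\lev\pi_Sp<\lev p$ for
$p\in P\setminus S$.
\item[(R2)] $\pi_S\pi_{S'}=\pi_S$. If $\pi_{S'}p\ne\pi_Sp$ then
$\lev\pi_{S'}p>\lev\pi_Sp$.
\item[(R3)] If $S\cap P_{<j}=S'\cap P_{<j}$, then $\pi_Sp=\pi_{S'}p$
whenever $\lev p<j$ or $p\in P_j\setminus S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\in S$ have maximal level subject to $p\in V_s$. By closedness,
maximality and~\eqref{eq:exceptions}, $p=s$ on $c(s')$ for every
$s'\in S$ with $\lev s'\le\lev s$. If $s'\in S$ has larger level then
$V_{s'}$ contains neither $p$ nor $s$. Thus
\begin{equation}\label{eq:same}
\forall\,s'\in S,\qquad p\in V_{s'}\iff s\in V_{s'}.
\end{equation}
(If $\lev s=d+1$ then $p=s$.) Uniqueness and (R1) follow
from~\eqref{eq:same} and Lemma~\ref{lem:cover}(i).
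Applying~\eqref{eq:same} to $S'$ gives $\pi_S\pi_{S'}=\pi_S$, and the
rest of (R2) then follows from (R1). In the situation of (R3), the point
$\pi_{S'}p$ has level less than $j$. So it lies in $S\cup\{o\}$ and is
fixed by $\pi_S$.
\end{proof}

\section{The space}\label{sec:space}

Let $q_0=2$ and $q_j=\kappa(q_{j-1}+3)+1$ for $1\le j\le d+1$. A
\emph{weight} is a function $w:P\to[0,\infty)$. Write $w^{<j}$ for the
weight that equals $w$ on $P_{<j}$ and vanishes elsewhere. For
$\lambda\ge0$ set
$$
\|w\|\eqdef\max_j\|w|_{P_j}\|_{\ell_{q_j}},\qquad
S_\lambda(w)\eqdef\overline{\{w>\lambda\}}.
$$
The set $S_\lambda(w)$ is a decreasing, right-continuous step function of
$\lambda$. So there is a unique weight $\overline w\ge w$ with
$\{\overline w>\lambda\}=S_\lambda(w)$ for all $\lambda\ge0$. The map
$w\mapsto\overline w$ is monotone and positively homogeneous.

\begin{lemma}\label{lem:closure}
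$\|\overline w\|\lesssim\|w\|$ for every weight $w$.
\end{lemma}

\begin{proof}
Let $\|w\|=1$, so that $\overline w\le1$. On $P_0$ we have
$\overline w=w$. For $j\ge1$ and $0<\lambda<1$ we have
$|\{w^{<j}>\lambda\}|\lesssim\lambda^{-q_{j-1}}$, so~\eqref{eq:growth}
gives
$$
|\{\overline w>\lambda\}\cap P_j|\le|\{w>\lambda\}\cap P_j|
+O(\lambda^{-\kappa q_{j-1}}).
$$
Integrate this against $q_j\lambda^{q_j-1}d\lambda$ over $(0,1)$, and use
$q_j>\kappa q_{j-1}$.
\end{proof}

Let $y$ be a function on $P\cup\{o\}$ with values in a Euclidean space
and with $y(o)=0$. We say that $w$ \emph{$K$-controls $y$ below level
$j$} if
$$
|y(p)-y(\pi_{S_\lambda(w)}p)|\le K\lambda\qquad
(\lambda\ge0,\ \lev p<j).
$$
When $j=d+2$ we omit the words ``below level $j$''. By (R2), control
below level $j$ implies that for all $p,p'$ of level less than $j$ and
every closed $S\supseteq S_\lambda(w)$,
\begin{equation}\label{eq:fibre}
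\pi_Sp=\pi_Sp'\implies|y(p)-y(p')|\le2K\lambda.
\end{equation}
By (R3), whether $w$ controls $y$ below level $j$ depends only on
$w^{<j}$.

Let $X$ be the space of real functions on $P\cup\{o\}$ that vanish at
$o$, and define
$$
[y]\eqdef\inf\{\|w\|:\ w\text{ $1$-controls }y\}.
$$
If $w$ $K$-controls $y$ then $Kw$ $1$-controls it. The constant weight
$\|y\|_\infty$ shows that $[y]<\infty$. Taking $\lambda=\|w\|$, for which
$S_\lambda(w)=\emptyset$, shows that
\begin{equation}\label{eq:sup}
\|y\|_\infty\le[y].
\end{equation}
If $w,w'$ $1$-control $y,y'$, then $\max\{w,w'\}$ $4$-controls $y+y'$,
by~\eqref{eq:fibre}. Hence $[\,\cdot\,]$ is a quasi-norm. It will turn
out to be equivalent to a norm.

For $i\in I$ define $x_i\in X$ by $x_i(p)=p(i)$ for $p\in P$. Let $S$ be
the smallest closed set that contains $\Gamma_0$ and contains
$\Gamma(s,i)$ for each of its elements $s$. Building it level by level,
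we see that $|S|\lesssim1$. By~\eqref{eq:exceptions} we have
$x_i=x_i\circ\pi_S$, so the indicator of $S$ $1$-controls $x_i$. Thus
\begin{equation}\label{eq:rows}
[x_i]\lesssim1.
\end{equation}
For $j\in J$ let $x_j^*$ be evaluation at the column
$M(\cdot,j)\in P_{d+1}$. Then~\eqref{eq:factor} holds, with the
bounds~\eqref{eq:sup} and~\eqref{eq:rows}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We shall use the lattice forms of the inequalities of Doob and Burkholder
(see~\cite{RdF,HNVW}). If $1<q<\infty$ and $(N_k)_{k=0}^n$ is an
$\ell_q$-valued dyadic martingale, then
\begin{equation}\label{eq:BDG}
\Big\|\max_k|N_k|\Big\|_{L_2(\ell_q)}\asymp\|N_n\|_{L_2(\ell_q)}\asymp
\Big\|\Big(\sum_{k=0}^n|dN_k|^2\Big)^{1/2}\Big\|_{L_2(\ell_q)}.
\end{equation}
Here the operations are coordinatewise and the constants depend only on
$q$. A process indexed by $k\in\{0,\ldots,n\}$ is \emph{predictable} if
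its $k$th term depends only on the coordinates $\e_m$ with $m<k$. For a
dyadic martingale, $(|dN_k|)$ is predictable. For a random weight $W$
write $\|W\|_2=(\E\|W\|^2)^{1/2}$.

Fix an $X$-valued dyadic martingale $(y_k)_{k=0}^n$, scalars
$\alpha_0,\ldots,\alpha_n\in[-1,1]$, and a deterministic weight $u$. Let
$\tilde y_k=\sum_{m\le k}\alpha_m\,dy_m$. We construct a predictable
nondecreasing sequence of weights $W_k\ge u$, one level at a time.

Suppose that the weights $W_k^{<j}$ have been defined, and let
$p\in P_j$. Let $U_k(p)$ be the least element of
$\{0\}\cup2^{\mathbb Z}$ that is at least
$\max\{\overline{W_k^{<j}}(p),\overline u(p)\}$, and put
$$
\rho_k(p)\eqdef\pi_Sp,\qquad\text{where }S=S_{U_k(p)}(W_k^{<j}).
$$
Both $U_k(p)$ and $\rho_k(p)$ are predictable, and $U_k(p)$ is
nondecreasing in $k$. Since $p\notin S$, the point $\rho_k(p)$ has level
less than $j$. Define
$$
N_k(p)\eqdef\sum_{m=0}^k\big(dy_m(p)-dy_m(\rho_m(p))\big),
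$$
and define $\tilde N_k(p)$ in the same way from $\tilde y$. These are
martingales, and $d\tilde N_m=\alpha_m\,dN_m$. Finally, let
$$
W_k(p)\eqdef U_k(p)+\max_{0\le m\le k}
\big(|N_{m-1}(p)|+|\tilde N_{m-1}(p)|+|dN_m(p)|\big).
$$
This is predictable and nondecreasing, and it dominates $U_k(p)$,
$|N_k(p)|$ and $|\tilde N_k(p)|$.

The bound on the number of levels enters as follows. While $U_k(p)$ keeps
a value $\lambda$, the sets $S_\lambda(W_k^{<j})$ increase. By (R2), each
change of $\rho_k(p)$ during this time raises its level. Therefore
\begin{equation}\label{eq:switches}
\parbox{0.82\textwidth}{the time range $\{0,\ldots,n\}$ splits into
intervals on which $U_k(p)$ and $\rho_k(p)$ are constant, with at most
$j+1$ intervals for each value of $U_k(p)$.}
\end{equation}

\begin{lemma}\label{lem:shadow}
For every $k$, the weight $W_k$ $O(1)$-controls $y_k$ and $\tilde y_k$.
Moreover, for every $p\in P$,
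\begin{equation}\label{eq:shadow}
\big|y_k(p)-y_k(\rho_k(p))-N_k(p)\big|\lesssim U_k(p).
\end{equation}
\end{lemma}

\begin{proof}
We treat $y$; the argument for $\tilde y$ is the same, with $\tilde N$ in
place of $N$. Assume inductively that $W_m$ $O(1)$-controls $y_m$ below
level $j$ for every $m$. This is trivial for $j=0$. Fix $p\in P_j$ and
omit it from the notation $U_k,\rho_k,N_k$. Summation by parts gives
\begin{equation}\label{eq:abel}
y_k(p)-y_k(\rho_k)-N_k=\sum_{m=0}^{k-1}
\big(y_m(\rho_m)-y_m(\rho_{m+1})\big).
\end{equation}
The set $S=S_{U_{m+1}}(W_m^{<j})$ is contained in the two sets that
define $\rho_m$ and $\rho_{m+1}$. By (R2),
$\pi_S\rho_m=\pi_Sp=\pi_S\rho_{m+1}$. Both $\rho_m$ and $\rho_{m+1}$ have
level less than $j$, so by~\eqref{eq:fibre} the $m$th term
of~\eqref{eq:abel} is $O(U_{m+1})$. It vanishes unless $m+1$ begins one
of the intervals in~\eqref{eq:switches}. The positive values of $U_{m+1}$
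are powers of $2$ not exceeding $U_k$, so summing a geometric series
proves~\eqref{eq:shadow}.

Now let $\lambda\ge0$, $S=S_\lambda(W_k^{<j})$ and $S'=S_\lambda(W_k)$.
If $p\in S'$ there is nothing to check. Otherwise $W_k(p)\le\lambda$, so
$U_k\le\lambda$ and $|N_k|\le\lambda$. By~\eqref{eq:shadow},
$|y_k(p)-y_k(\rho_k)|\lesssim\lambda$. By (R3) and (R2),
$\pi_{S'}p=\pi_Sp=\pi_S\rho_k$, and the inductive hypothesis gives
$|y_k(\rho_k)-y_k(\pi_S\rho_k)|\lesssim\lambda$. Hence $W_k$
$O(1)$-controls $y_k$ below level $j+1$.
\end{proof}

Lemma~\ref{lem:shadow} shows that $[\tilde y_n]\lesssim\|W_n\|$. By
Lemma~\ref{lem:closure} and~\eqref{eq:BDG},
\begin{align}
\|U_n\|_{L_2(\ell_{q_j}(P_j))}&\lesssim\|W_n^{<j}\|_2+\|u\|,
\label{eq:U}\\
\|W_n^{<j+1}\|_2&\lesssim\|W_n^{<j}\|_2+\|u\|
+\|N_n\|_{L_2(\ell_{q_j}(P_j))}.\label{eq:recursion}
\end{align}
We now estimate the last term in two ways. The first yields the $\UMD$
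property and the second yields type $2$.

\begin{lemma}\label{lem:umd}
$\E[\tilde y_n]^2\lesssim\E[y_n]^2$.
\end{lemma}

\begin{proof}
Take $u=0$. Let $w$ be a random weight that $1$-controls $y_n$ and
satisfies $\|w\|\le2[y_n]$. Fix $j$ and put $v=\max\{w,W_n^{<j}\}$. For
$p\in P_j$ let $\lambda=2\overline v(p)$, so that $\lambda\ge U_n(p)$.
The point $p'=\pi_{S_\lambda(v)}p$ has level less than $j$,
and~\eqref{eq:fibre} gives $|y_n(p)-y_n(p')|\le2\lambda$. With
$S=S_\lambda(W_n^{<j})$, (R2) gives $\pi_Sp'=\pi_Sp=\pi_S\rho_n(p)$. By
Lemma~\ref{lem:shadow} and~\eqref{eq:fibre}, it follows that
$|y_n(p')-y_n(\rho_n(p))|\lesssim\lambda$. Combining these estimates
with~\eqref{eq:shadow}, we obtain
$$
|N_n(p)|\lesssim\overline v(p).
$$
Lemma~\ref{lem:closure} and~\eqref{eq:recursion} now give
$\|W_n^{<j+1}\|_2\lesssim\|W_n^{<j}\|_2+\|w\|_2$. After $d+2$ steps we
get $\|W_n\|_2\lesssim\|w\|_2$.
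\end{proof}

Take $\alpha_0=1$ and $\alpha_1=\cdots=\alpha_n=0$ in
Lemma~\ref{lem:umd}. This shows that the average of any $2^n$ elements of
$B=\{y:[y]\le1\}$ has quasi-norm $O(1)$. Such averages are dense in the
convex hull of $B$. Hence the gauge $\|\cdot\|_X$ of this convex hull is
a norm with $\|y\|_X\asymp[y]$. By Lemma~\ref{lem:umd} again, the $\UMD$
constant of $(X,\|\cdot\|_X)$ is $O(1)$.

For type $2$ we need the $\e$-net theorem, in the following
form~\cite{BEHW}. Let $\mathcal A$ be a family of subsets of a finite
probability space that has at most $\Pi(l)$ traces on every set of at
most $l$ points. If $l\ge8/\e$ and $2\Pi(2l)2^{-\e l/2}<1$, then some set
of at most $l$ points meets every $A\in\mathcal A$ of measure greater
than $\e$.

\begin{lemma}\label{lem:square}
Let $z_1,\ldots,z_n\in X$. The $\ell_2^n$-valued function
$z=(z_1,\ldots,z_n)$ is $O(1)$-controlled by a weight $u$ with
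$\|u\|^2\lesssim\sum_m[z_m]^2$.
\end{lemma}

\begin{proof}
We may assume that every $z_m$ is nonzero. Let $w_m$ $1$-control $z_m$,
with $a_m\eqdef\|w_m\|\le2[z_m]$. Normalize so that $\sum_ma_m^2=1$, and
give the index $m$ probability $a_m^2$. Note that
$\|z_m\|_\infty\le a_m$. Suppose that $u^{<j}$ has been constructed, has
norm $O(1)$, and $O(1)$-controls $z$ below level $j$.

For each $\lambda\in\{1,\frac12,\frac14,\ldots\}$ we construct a closed
set $R^\lambda$. Let $R_m=S_{\lambda a_m}(w_m^{<j})$, and for
$p,p'\in P\cup\{o\}$ let
$$
A_{p,p'}\eqdef\{m:\ \pi_{R_m}p\ne\pi_{R_m}p'\}.
$$
If $j=0$ all of these sets are empty, and we put $R^\lambda=\emptyset$.
If $j\ge1$, each $R_m$ is the closure of $O(\lambda^{-q_{j-1}})$ points.
Given $l$ indices, let $R$ be the closure of the union of the
corresponding sets $R_m$. By (R2), the trace of $A_{p,p'}$ on these
indices is determined by $(\pi_Rp,\pi_Rp')$. So~\eqref{eq:growth} gives
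$\Pi(l)\lesssim(l\lambda^{-q_{j-1}})^{2\kappa}$. By the $\e$-net theorem
there is a set $L$ of $O(\lambda^{-3})$ indices that meets every
$A_{p,p'}$ of measure greater than $\lambda^2$. Let $R^\lambda$ be the
closure of
$$
\{u^{<j}>\lambda\}\cup\bigcup_{m\in L}\{w_m^{<j}>\lambda a_m\}.
$$
Then $|R^\lambda|\lesssim\lambda^{-\kappa(q_{j-1}+3)}=\lambda^{1-q_j}$.
By (R2), the set $A_{p,\pi_{R^\lambda}p}$ misses $L$ for every $p$.
Consequently, for all $j\ge0$,
\begin{equation}\label{eq:net}
\sum_{m\in A_{p,p'}}a_m^2\le\lambda^2\qquad\text{if }p'=\pi_{R^\lambda}p.
\end{equation}

For $p\in P_j$ define
$$
u(p)\eqdef\Big(\sum_m\overline{w_m}(p)^2\Big)^{1/2}
+\sup\{2\lambda:\ p\in R^\lambda\},
$$
with $\sup\emptyset=0$. The first term has norm $O(1)$ in
$\ell_{q_j}(P_j)$, by Minkowski's inequality and
Lemma~\ref{lem:closure}. So does the second, because
$\sum_\lambda\lambda^{q_j}|R^\lambda|\lesssim1$.

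It remains to check control at $p\in P_j$ with a threshold $\mu$. The
case $\mu\ge1$ is trivial because $|z|\le1$, and the case $\mu=0$ follows
by right-continuity. So let $0<\mu<1$. We may assume that
$p\notin S_\mu(u^{<j+1})$, and then $u(p)\le\mu$. Let $\lambda$ be the
power of $2$ in $(\mu/2,\mu]$. Then $p\notin R^\lambda$, so
$p'=\pi_{R^\lambda}p$ has level less than $j$.

If $m\in A_{p,p'}$ we use $|z_m(p)-z_m(p')|\le2a_m$. If
$m\notin A_{p,p'}$, put $t=\max\{\lambda a_m,\overline{w_m}(p)\}$,
$S=S_t(w_m^{<j})$ and $S'=S_t(w_m)$. Then $S\subseteq R_m$ and
$p\notin S'$. By (R2) and (R3),
$\pi_{S'}p=\pi_Sp=\pi_Sp'=\pi_{S'}p'$, so $|z_m(p)-z_m(p')|\le2t$.
Together with~\eqref{eq:net}, this gives
$|z(p)-z(p')|\lesssim\lambda+u(p)\lesssim\mu$.

Finally, $S_\mu(u^{<j})\subseteq R^\lambda$. By (R2) and (R3), the image
of $p$ under $\pi_{S_\mu(u^{<j+1})}$ is therefore the image of $p'$ under
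$\pi_{S_\mu(u^{<j})}$. The inductive hypothesis, applied at $p'$,
completes the step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the type $2$ inequality remains. Let $z_1,\ldots,z_n\in X$, and let
$u$ be given by Lemma~\ref{lem:square}. Run the construction above with
this $u$, with $y_k=\sum_{m=1}^k\e_mz_m$, and with all $\alpha_m=1$.

Fix $p\in P_j$ and one of the intervals in~\eqref{eq:switches}, on which
$U_k(p)=\lambda$ and $\rho_k(p)=\rho$. Let $S=S_\lambda(u^{<j})$ and
$S'=S_\lambda(u)$. Since $W_k\ge u$, (R2) gives $\pi_S\rho=\pi_Sp$. Since
$\lambda\ge\overline u(p)$, we have $p\notin S'$, and (R3) gives
$\pi_{S'}\rho=\pi_{S'}p$. By~\eqref{eq:fibre}, the interval contributes
at most $|z(p)-z(\rho)|^2\lesssim\lambda^2$ to $\sum_k|dN_k(p)|^2$.
Summing over the intervals, we find that
$$
\Big(\sum_k|dN_k(p)|^2\Big)^{1/2}\lesssim U_n(p).
$$
Now~\eqref{eq:BDG}, \eqref{eq:U} and~\eqref{eq:recursion} give
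$\|W_n^{<j+1}\|_2\lesssim\|W_n^{<j}\|_2+\|u\|$. Hence
$$
\E\Big\|\sum_{m=1}^n\e_mz_m\Big\|_X^2\lesssim\|W_n\|_2^2\lesssim\|u\|^2
\lesssim\sum_{m=1}^n\|z_m\|_X^2.\qedhere
$$
\end{proof}

\section{Proof of Corollary~\ref{cor:interpolation}}

Let $I$ and $J$ both be the disjoint union of the sets $\F_\ell^2$ over
all primes $\ell$. Put $M((x,y),(a,b))=1$ if the two pairs lie in the
same plane and $y=ax+b$, and put $M=-1$ otherwise. Two points lie on at
most one line, so $M$ has no ladder of length $4$. Let $X$, $(x_i)$ and
$(x_j^*)$ be given by Theorem~\ref{thm:main}(b).

Equip $\F_\ell^2$ with the uniform probability measure and define
$$
A_\ell f(a,b)\eqdef\E_{x}f(x,ax+b)-\E f.
$$
For a Banach space $Y$, let $\|A_\ell\|_Y$ be the norm of $A_\ell$ on
$L_2(\F_\ell^2;Y)$. This quantity is at most $2$, and it does not
increase on passing to a subspace or a quotient. Taking $f(i)=x_i$ we get
$\E_j\,x_j^*(A_\ell f(j))=2-2/\ell\ge1$, so
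\begin{equation}\label{eq:lower}
\inf_\ell\|A_\ell\|_X>0.
\end{equation}

On the other hand, $A_\ell$ maps the characters of $\F_\ell^2$ to
mutually orthogonal functions of norm $0$ or $\ell^{-1/2}$. So its
Hilbertian norm is $\ell^{-1/2}$. If $Z$ has type $p$ and cotype $q$,
each $n$-dimensional subspace of $Z$ is within Banach--Mazur distance
$C_Zn^{1/p-1/q}$ of a Hilbert space~\cite{KRT}. A function on
$\F_\ell^2$ takes its values in a subspace of dimension at most $\ell^2$,
and therefore $\|A_\ell\|_Z\le C_Z\ell^{2(1/p-1/q)-1/2}$. If
$1/p-1/q<1/4$, interpolation gives
$$
\|A_\ell\|_{[Z,Y]_\theta}\le2^\theta\|A_\ell\|_Z^{1-\theta}
\xrightarrow[\ell\to\infty]{}0.
$$
By~\eqref{eq:lower}, $X$ is not isomorphic to a subspace of a quotient of
$[Z,Y]_\theta$, regarded as a real space. The same applies to the
complexification of $X$.\qed

\section{Proof of Theorem~\ref{thm:real}}

We first show that $M$ is stable. Fix $\e\in(0,1)$ and choose $\eta>0$
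with $(1-\e)(1+\eta)^3<1$. Consider an $\e$-ladder with rows $(x_k,y_k)$
and columns $(a_l,b_l)$. Its entries with $k>l$ lie in $[\e,1]$. If the
ladder is long enough, Ramsey's theorem gives eight indices
$l_1<k_1<l_2<\cdots<l_4<k_4$ among which all such entries lie in
$[\beta,(1+\eta)\beta]$, where $\beta$ is the smallest of them. Let
$$
B_{rs}=y_{k_r}+a_{l_s}x_{k_r}+b_{l_s}\qquad(1\le r,s\le4).
$$
Then $\beta\le|B_{rs}|\le(1+\eta)\beta$ for $s\le r$, while
$|B_{rs}|\le\beta-\e\le(1-\e)\beta$ for $s>r$. The absolute value on
$\mathcal O$ is multiplicative, so the diagonal term in the expansion of
$\det B$ is strictly larger in absolute value than every other term. By
the ultrametric inequality, $\det B\ne0$. This is impossible, since $B$
is the product of a $4\times3$ and a $3\times4$ matrix.

For the second assertion, let $X$ have type $p>1$. We need a weak form of
Bourgain's Hausdorff--Young inequality~\cite{Bou82}.

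\begin{lemma}\label{lem:walsh}
There is $k\in\N$ such that all $(v_\xi)_{\xi\in\F_2^k}\subseteq X$
satisfy
$$
\E_\eta\big\|\E_\xi(-1)^{\langle\xi,\eta\rangle}v_\xi\big\|^2\le
\tfrac14\,\E_\xi\|v_\xi\|^2.
$$
\end{lemma}

\begin{proof}
By Jensen's inequality we may replace the inner average by an average
over independent uniform points $\xi_1,\ldots,\xi_r$, and take the
expectation over these points outside. If they are affinely independent,
then the signs $(-1)^{\langle\xi_l,\eta\rangle}$ become independent and
uniform after multiplication by a common random sign. Given any one of
the points, the probability of affine dependence is at most $2^{r-k}$.
The left hand side is thus at most
$(T^2r^{2/p-2}+2^{r-k})\E_\xi\|v_\xi\|^2$, where $T$ is the type $p$
constant of $X$ for second moments. Choose $r$ and then $k$ large.
\end{proof}

Let $R=\F_2[\tau]/(\tau^N)$, and let all averages be uniform. For
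$k\le m<N$, let $\Lambda_m$ be the set of additive characters $\chi$ of
$\tau^{m+1-k}R$ that are trivial on $\tau^{m+1}R$ and satisfy
$\chi(\tau^m)=-1$. Thus $|\Lambda_m|=2^{k-1}$. The next lemma is the
iteration of~\cite{Laf}.

\begin{lemma}\label{lem:lafforgue}
Let $\chi\in\Lambda_m$. Suppose that $h:R^2\to X$ takes values in the
unit ball and satisfies $h(x,y+c)=\chi(c)h(x,y)$ for all
$c\in\tau^{m+1-k}R$. Then
$$
\big(\E_{a,b}\|\E_xh(x,ax+b)\|^2\big)^{1/2}\le2^{-\lfloor m/k\rfloor}.
$$
\end{lemma}

\begin{proof}
Put $G_i(x,a,y)=\E_{x'\in\tau^iR}\,h(x+x',y+ax')$. The quantity to be
estimated is $\|G_0\|_{L_2(X)}$. Let $i+k\le m$, and let $\xi,\eta$ range
over the polynomials of degree less than $k$. The function $G_{i+k}$ is
unchanged when a multiple of $\tau^{m+1-i-k}$ is added to $a$, and it
transforms in the variable $y$ as $h$ does. Therefore
$$
G_i(x,a+\tau^{m+1-i-k}\eta,y)=\E_\xi\,\chi(\tau^{m+1-k}\xi\eta)\,
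G_{i+k}(x+\tau^i\xi,\,a,\,y+a\tau^i\xi).
$$
The pairing $\chi(\tau^{m+1-k}\xi\eta)$ is nondegenerate, because every
$\xi\ne0$ divides $\tau^{k-1}$ modulo $\tau^k$. Apply
Lemma~\ref{lem:walsh} and average over $(x,a,y)$. This gives
$\|G_i\|_{L_2(X)}\le\frac12\|G_{i+k}\|_{L_2(X)}$, which we iterate
$\lfloor m/k\rfloor$ times.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:real}]
Let $M'((x,y),(a,b))=\langle g(a,b),f(x,y)\rangle$, where
$\|f\|_X\le1$ and $\|g\|_{X^*}\le C$ pointwise. Fix integers $L\ge1$ and
$k\le n<N$. Identify $R$, as a set, with the polynomials of degree less
than $N$ in $\tau=t^{1/L}\in\mathcal O$. For $z\in R$ let
$$
\phi(z)\eqdef\E_{x,a,b\in R}\langle g(a,b),f(x,ax+b+z)\rangle,
$$
where $ax+b+z$ is computed in $R$. On the pairs that occur in $\phi(0)$
we have $M\le2^{-N/L}$. On those that occur in $\phi(\tau^n)$ we have
$M=2^{-n/L}$. Hence
\begin{equation}\label{eq:gap}
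2\|M-M'\|_\infty\ge2^{-n/L}-2^{-N/L}-|\phi(\tau^n)-\phi(0)|.
\end{equation}

Let $E_mf(x,y)=\E_{c\in\tau^mR}f(x,y+c)$. For $\chi\in\Lambda_m$ let
$h_\chi(x,y)=\E_{c\in\tau^{m+1-k}R}\,\chi(c)f(x,y+c)$. Then
$E_{m+1}f-E_mf=\sum_{\chi\in\Lambda_m}h_\chi$, so on $R^2$ we have
$$
f=E_nf+\sum_{m=n}^{N-1}\sum_{\chi\in\Lambda_m}h_\chi.
$$
The term $E_nf$ contributes equally to $\phi(0)$ and to $\phi(\tau^n)$.
Each $h_\chi$ satisfies the hypotheses of Lemma~\ref{lem:lafforgue}.
Consequently,
$$
|\phi(\tau^n)-\phi(0)|\le2^kC\sum_{m=n}^\infty2^{-\lfloor m/k\rfloor}.
$$
This bound does not depend on $N$ or $L$. Letting $N\to\infty$, then
$L\to\infty$, and finally $n\to\infty$ in~\eqref{eq:gap}, we conclude
that $\|M-M'\|_\infty\ge1/2$.
\end{proof}

\end{document}
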